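\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\Th}{Th}

\title{Nearly optimal embeddings of $k$-skeleta into $2k$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pat\'ak and Tancer proved that $n\le(2k+1)+(k+1)\beta$ whenever the $k$-skeleton of the $n$-simplex almost embeds into a compact PL $2k$-manifold with $k$th mod~$2$ Betti number $\beta$. We determine the optimal bound up to an additive constant depending only on $k$: it is
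\[
\Bigl(\tfrac{(2k+1)!}{k!}\,\beta\Bigr)^{1/(k+1)}+O_k(1).
\]
The upper estimate is K\"uhnel's inequality, recently proved by Adiprasito and Hakavuori. Our contribution is a matching construction for every $k$. It gives PL embeddings into closed $(k-1)$-connected manifolds, and so extends the Ringel--Youngs theorem to all dimensions, up to a term of lower order. We also sharpen K\"uhnel's inequality when $\beta$ is odd and $k\notin\{1,2,4,8\}$.

The main tool is a family of branched covers of the moduli space of pointed rational curves, in which plane trees give rise to disjoint $k$-simplices.
\end{abstract}

\section{Introduction}

\subparagraph{Motivation.}
Let $\Delta_n^{(k)}$ be the $k$-skeleton of the $n$-simplex. We do three things:
\begin{enumerate}[1)]
\item embed $\Delta_n^{(k)}$ into a $2k$-manifold whose middle Betti number is asymptotically as small as possible (Theorem~\ref{t:main});
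\item deduce the answer to K\"uhnel's problem up to an additive constant (Corollary~\ref{c:optimal});
\item deduce the same for a Radon-type theorem on manifolds (Corollary~\ref{c:radon}).
\end{enumerate}

For graphs on surfaces the story has two halves. Heawood's inequality limits the size of a complete graph on a given surface, and the constructions of Ringel and Youngs~\cite{RY} show that this limit is the right one. In higher dimensions, K\"uhnel~\cite{K94} conjectured that an embedding of $\Delta_n^{(k)}$ into a closed $(k-1)$-connected $2k$-manifold $M$ forces
\begin{equation}\label{e:kuhnel}
\binom{n-k-1}{k+1}\le\binom{2k+1}{k+1}\beta_k(M;\Z_2).
\end{equation}
Goaoc, Mabillard, Pat\'ak, Pat\'akov\'a, Tancer and Wagner~\cite{GMP} bounded $n$ linearly in $\beta_k$. Pat\'ak and Tancer~\cite[Theorem~1]{PT} improved this to $n\le(2k+1)+(k+1)\beta_k$, and Dzhenzher and Skopenkov~\cite{DS} to $n=O_k(\sqrt{\beta_k}+1)$. Adiprasito~\cite{A} treated sufficiently tame embeddings. Very recently, Adiprasito and Hakavuori~\cite{AH} proved~\eqref{e:kuhnel} in general.

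The second half has been missing. For $k\ge2$, equality in~\eqref{e:kuhnel} occurs in a few sporadic triangulations, such as the $9$-vertex $\C P^2$ and the $16$-vertex K3 surface; see the survey~\cite{K23}. A thickening of $\Delta_n^{(k)}$ has $\beta_k=\binom n{k+1}$, which is asymptotically $\binom{2k+1}{k+1}$ times the value permitted by~\eqref{e:kuhnel}. As far as we know, it was open for every $k\ge2$ whether the constant in~\eqref{e:kuhnel} is correct for large $n$.

\subsection{The K\"uhnel problem and Radon-type results}

Our main result says that it is.

\begin{theorem}\label{t:main}
For every $k\ge1$ there is a constant $C_k$ with the following property. For every $n\ge1$, the complex $\Delta_n^{(k)}$ PL embeds into a closed orientable $(k-1)$-connected PL $2k$-manifold $M$ with
\[
\beta_k(M;\Z_2)\le\binom{n+1}{k+1}\Big/\binom{2k+1}{k+1}+C_kn^k .
\]
If $k\ne2$, then $M$ can be taken to be a connected sum of copies of $S^k\times S^k$.
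\end{theorem}

A continuous map of a simplicial complex is an \emph{almost embedding} if disjoint faces have disjoint images. We quote the upper bound in the following form, which combines \cite[Proposition~16]{PT} with the proof of \cite[Conjecture~18]{PT} given in \cite[Appendix~D]{AH}. It is not used in the proof of Theorem~\ref{t:main}.

\begin{theorem}[Adiprasito--Hakavuori]\label{t:AH}
Let $n\ge2k+1$ and let $f$ be an almost embedding of $\Delta_n^{(k)}$ into a compact PL $2k$-manifold $M$. Let $\Lambda$ be the pullback under $f$ of the mod~$2$ intersection form of $M$. Then $\binom{n-k-1}{k+1}\le\binom{2k+1}{k+1}\rank\Lambda$. In particular,~\eqref{e:kuhnel} holds.
\end{theorem}

Let $n_k(\beta)$ be the largest $n$ such that $\Delta_n^{(k)}$ almost embeds into some compact PL $2k$-manifold with $\beta_k(M;\Z_2)\le\beta$. This is the best possible bound in \cite[Theorem~1(i)]{PT}.

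\begin{corollary}\label{c:optimal}
We have $n_k(\beta)=\bigl(\frac{(2k+1)!}{k!}\beta\bigr)^{1/(k+1)}+O_k(1)$. The same formula holds if we allow only PL embeddings into closed $(k-1)$-connected manifolds.
\end{corollary}

\begin{proof}
Put $c=\frac{(2k+1)!}{k!}=(k+1)!\binom{2k+1}{k+1}$. Theorem~\ref{t:AH} gives $(n-2k-1)^{k+1}\le c\beta$. The bound in Theorem~\ref{t:main} is at most $(n+C)^{k+1}/c$ for a suitable $C=C(k)$.
\end{proof}

Thus~\eqref{e:kuhnel} can be improved by at most an additive constant in $n$. We do not determine this constant. For most $k$ some improvement is indeed possible.

\begin{proposition}\label{p:parity}
In the setting of Theorem~\ref{t:AH}, if $k\notin\{1,2,4,8\}$, then
\[
\binom{n-k-1}{k+1}\le\binom{2k+2}{k+1}\Bigl\lfloor\tfrac12\beta_k(M;\Z_2)\Bigr\rfloor .
\]
\end{proposition}

For example, $n_k(1)=2k+1$ for these $k$, whereas~\eqref{e:kuhnel} allows $n=3k+2$.

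\begin{proof}
We show that $\Lambda$ is alternating, and hence has even rank. It suffices to check that $\Lambda(z,z)=0$ when $z$ is the boundary of a $(k+1)$-simplex. Pass to the double of $M$ if it has boundary. The sphere $z$ has no cohomology in degrees strictly between $0$ and $k$, so Wu's formulas give $\Lambda(z,z)=\langle f^*w_k(M),z\rangle$. A spherical fibration over $S^k$ with $w_k\ne0$ has a Thom space with two cells on which $Sq^k\ne0$. By Adams' theorem~\cite{Ad}, this requires $k\in\{1,2,4,8\}$.
\end{proof}

\paragraph{Radon-type theorems.}
Consider a closure operator $\cl$ on a compact PL $2k$-manifold $M$, and a finite set $P\subseteq M$ such that $\cl S$ is $k$-connected for all nonempty $S\subseteq P$ with $|S|\le k+1$. Let $r_k(\beta)$ be the least $r$ such that $|P|\ge r$ and $\beta_k(M;\Z_2)\le\beta$ always force two disjoint nonempty subsets of $P$ to have intersecting closures.

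\begin{corollary}\label{c:radon}
We have $r_k(\beta)=\bigl(\frac{(2k+1)!}{k!}\beta\bigr)^{1/(k+1)}+O_k(1)$.
\end{corollary}

\begin{proof}
If there are no such subsets, the proof of \cite[Theorem~2]{PT} produces an almost embedding of $\Delta_{|P|-1}^{(k)}$. This gives the upper bound. For the lower bound, take $K=\Delta_n^{(k)}\subseteq M$ from Theorem~\ref{t:main} and let $P$ be its vertex set. Let $\cl S$ be the smallest induced subcomplex containing $S$ if $S\subseteq|K|$, and $\cl S=M$ otherwise. Disjoint subsets of $P$ then have disjoint closures.
\end{proof}

\subsection{Idea of the construction}

Let $U$ be the space of configurations of $k+2$ labelled points in $\C$ modulo affine maps. It has real dimension $2k$ and Euler characteristic $(-1)^kk!$. Every plane tree on $k+2$ labelled vertices gives an open $k$-simplex in $U$ whose boundary lies at infinity, and these simplices are disjoint. There are $k!\binom{2k+1}{k+1}$ such trees. The quotient of the two numbers is exactly the constant in~\eqref{e:kuhnel}.

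In a large cover branched at infinity, the $k$-simplices and the middle Betti number are multiplied by the degree, while everything at infinity becomes negligible. The lifted simplices then model a simplicial complex with the optimal ratio. It remains to tile $\Delta_n^{(k)}$ by pieces of this complex and to glue the corresponding manifolds.

Several ingredients are classical. The covers are of the kind introduced by Hirzebruch~\cite{Hi}; for $k=1$ the model is a Fermat curve with its embedded complete tripartite graph. The choice of plane trees is suggested by the ribbon graph decomposition of moduli space~\cite{Ha}, and we realize them through critical values of polynomials~\cite{Lo,LZ}. The last step of the tiling is in the spirit of algebraic constructions of designs, such as the template in~\cite{Ke}. For $k\ge3$ the gluing relies on the completeness theorem of Pat\'ak and Tancer.

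\subparagraph{Organization.}
Section~\ref{s:prelim} collects the results we quote. The pieces are built in Section~\ref{s:cover} and packed in Section~\ref{s:pack}. They are glued in Section~\ref{s:glue}, which completes the proof of Theorem~\ref{t:main}. Section~\ref{s:open} lists what remains open.

\section{Preliminaries}\label{s:prelim}

The case $k=1$ of Theorem~\ref{t:main} follows from~\cite{RY}. From now on we fix $k\ge2$ and put
\[
d=k+1,\qquad m=k+2,\qquad \kappa=\binom{2k+1}{k+1}.
\]
All constants implicit in $O(\cdot)$ depend only on $k$. Betti numbers are rational unless coefficients are shown. We use the triangulation theorem for compact semialgebraic sets~\cite{BCR}, and the fact that semialgebraic triangulations are unique up to PL homeomorphism~\cite{SY}.

\subsection{Embeddings from bilinear forms}

Let $K$ be a $k$-complex and let $h\colon|K|\to\R^{2k}$ be a general position map. We write $h(\sigma)\cdot h(\tau)$ for the integer intersection number. The following is a special case of \cite[Theorem~6]{PT}.

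\begin{theorem}[Pat\'ak--Tancer]\label{t:PT}
Let $k\ge3$ and let $M$ be a compact $(k-1)$-connected PL $2k$-manifold with intersection form $\Omega$. Suppose that a homomorphism $\psi\colon C_k(K;\Z)\to H_k(M;\Z)$ satisfies $\Omega(\psi(\sigma),\psi(\tau))=h(\sigma)\cdot h(\tau)$ for all disjoint $k$-faces $\sigma,\tau$. Then $K$ PL embeds into $M$.
\end{theorem}

\begin{lemma}\label{l:form}
Let $k\ge3$ and let $K$ have $n+1$ vertices. Let $\Theta$ be a $(-1)^k$-symmetric integer bilinear form on $C_k(K;\Z)$ with $\Theta(\sigma,\tau)=h(\sigma)\cdot h(\tau)$ for disjoint $\sigma,\tau$. If $\Theta$ vanishes on $L\times L$ for a subgroup $L$ of corank $r$, then $K$ PL embeds into a connected sum of at most $r+n+1$ copies of $S^k\times S^k$.
\end{lemma}

\begin{proof}
Suppose first that $k$ is even, and order the vertices. For a vertex $v$, let $y_v(\sigma)=1$ if $v=\min\sigma$ and $\Theta(\sigma,\sigma)$ is odd, and $y_v(\sigma)=0$ otherwise. Add $\sum_vy_v\otimes y_v$ to $\Theta$, and intersect $L$ with the kernels of the $y_v$. This does not change the values on disjoint pairs, makes $\Theta$ even, and raises the corank by at most $n+1$. For odd $k$ we have $\Theta(z,z)=0$ already.

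We may assume that $L$ is a direct summand. Let $e_1,\dots,e_s$ be a basis of a complement, and let $\xi_1,\dots,\xi_s$ be the dual functionals vanishing on $L$. Define functionals $\eta_i$ by $\eta_i=\Theta(e_i,\cdot)$ on $L$ and on the $e_j$ with $j>i$, by $\eta_i(e_i)=\frac12\Theta(e_i,e_i)$, and by $\eta_i(e_j)=0$ for $j<i$. Then
\[
\Theta=\sum_i\bigl(\xi_i\otimes\eta_i+(-1)^k\eta_i\otimes\xi_i\bigr).
\]
So $\Theta$ is a pullback of the intersection form of the connected sum of $s$ copies of $S^k\times S^k$, and Theorem~\ref{t:PT} applies.
\end{proof}

\subsection{Configurations and polynomials}

Let $\PP\cong\C P^k$ be the projectivization of $\{z\in\C^m:\sum z_i=0\}$, and let $U\subseteq\PP$ be the set where all coordinates are distinct. This is the affine variety $M_{0,m+1}$. Forgetting the points one at a time shows that $\chi(U)=(-1)^kk!$.

The compactification $\overline U=\overline M_{0,m+1}$ is an iterated blow-up of $\PP$ with the following properties~\cite{Ka,DP}. It is smooth and projective. The complement $\overline U\setminus U$ is a normal crossing divisor with components $D_S$, where $S\subseteq[m]$ and $2\le|S|<m$. If $D_S$ meets $D_{S'}$, then $S$ and $S'$ are nested or disjoint. A function $\prod(z_i-z_j)^{\alpha_{ij}}$ of degree zero has order $\sum_{\{i,j\}\subseteq S}\alpha_{ij}$ along $D_S$. For $k=2$, only the four points with three equal coordinates are blown up.

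For $z$ with $\sum z_i=0$, put $f_z(\zeta)=\prod_i(\zeta-z_i)$. We use the Lyashko--Looijenga theorem (\cite{Lo}, \cite[Chapter~5]{LZ}): \emph{the map sending $z$ to the multiset of the $d$ critical values of $f_z$ is proper and has finite fibres, and it is a covering over the multisets of $d$ distinct nonzero numbers.}

\section{Simplices in branched covers}\label{s:cover}

We construct a $d$-uniform hypergraph $F$, with an integer linear form $\ell_v$ on $\Z^d$ for every vertex $v$, such that:
\begin{enumerate}[(F1)]
\item For every edge $e$, the forms $\ell_v$, $v\in e$, are a basis of the dual of $\Z^d$.
\item There is an edge $e_*=\{v_1,\dots,v_d\}$ with $\ell_{v_i}(g)=g_i$. If $i\ne j$ and $\rho$ is a $k$-set such that $\rho\cup\{v_i\}$ and $\rho\cup\{v_j\}$ are edges, then $g_i+g_j$ is a linear combination of the $\ell_v$, $v\in\rho$.
\end{enumerate}
For $\Phi\subseteq\Z_N^d$, let $K_\Phi$ be the complex generated by the $k$-faces
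\[
e(g)=\{(v,\ell_v(g)):v\in e\}\subseteq V(F)\times\Z_N,\qquad e\in E(F),\ g\in\Phi .
\]
By (F1) these faces are distinct, so there are $|E(F)||\Phi|$ of them. We measure the boundary of $\Phi$ by $\partial\Phi=\sum_u|\Phi\,\triangle\,(\Phi+u)|$, where $u$ runs over the $d$ unit vectors.

\begin{proposition}\label{p:pieces}
There are $F$ and $(\ell_v)$ satisfying {\rm(F1)} and {\rm(F2)}, and an even integer $N_0$, such that the following holds for all $N$ coprime to $N_0$. There is a triangulated smooth projective variety $X$ of complex dimension $k$, possibly disconnected, and for every $\Phi\subseteq\Z_N^d$ there are subcomplexes $P_\Phi\subseteq X_\Phi\subseteq X$ and a semialgebraic map $\pi\colon P_\Phi\to|K_\Phi|$ with these properties.
\begin{enumerate}[{\rm(a)}]
\item The map $\pi$ is a homeomorphism over every open $k$-face. The preimage $Q_\Phi$ of the $(k-1)$-skeleton has dimension less than $k$ and has $O(N^k)$ simplices. If $k=2$, then $\pi$ is a finite covering over every open edge.
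\item Up to an error $O(N^k+\partial\Phi)$, we have $\beta_k(X_\Phi)=|E(F)||\Phi|/\kappa$ and $\beta_j(X_\Phi)=0$ for $j\ne k$.
\item $X_\Phi$ can be made simply connected by attaching $O(N^k+\partial\Phi)$ cells of dimension at most two.
\item There are a compact semialgebraic $k$-dimensional cell complex $\widehat P_\Phi$ and a semialgebraic map $\iota\colon\widehat P_\Phi\to P_\Phi$, which is a homeomorphism over $P_\Phi\setminus Q_\Phi$, such that $\iota^{-1}(Q_\Phi)$ is a subcomplex with $O(N^k)$ cells and the Chern classes $\iota^*c_i(X)$, $i\ge1$, are divisible by two.
\end{enumerate}
\end{proposition}

\subsection{Plane trees}

A \emph{plane tree} is a tree on the vertex set $[m]$ with a cyclic order of the edges at every vertex. There are $(m-2)!/\prod(\delta_i-1)!$ trees with degrees $\delta_1,\dots,\delta_m$, and each carries $\prod(\delta_i-1)!$ plane structures. There are $\binom{2m-3}{m-1}=\kappa$ degree sequences. Hence there are exactly $k!\,\kappa$ plane trees.

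The \emph{side} $A(\eta)\subseteq[d]$ of an edge $\eta$ of $T$ is the vertex set of the component of $T-\eta$ that does not contain $m$. The set of sides determines the underlying tree. Let $\Delta_T$ be the $k$-simplex with barycentric coordinates $x_\eta$ indexed by the edges of $T$.

For every plane tree $T$ and every edge $\eta$ of $T$, choose a unit complex number $\theta_{T,\eta}$. We require that at each vertex the counterclockwise order of these numbers is the given cyclic order. This is an open condition, and it can be met by adding the leaves one by one. After a perturbation, all the quotients $\theta_{T,\eta}/\theta_{T,\eta'}$ with $\eta\ne\eta'$, taken over all $T$, are distinct and different from $1$.

Fix an interior point $x$ of $\Delta_T$. To the loop that follows the segment $[0,x_\eta\theta_{T,\eta}]$ and encircles its end, assign the transposition of the two ends of $\eta$. The product of the transpositions of a tree, in any order, is an $m$-cycle. So Riemann's existence theorem and the Riemann--Hurwitz formula give a polynomial $f_z$ with critical values $x_\eta\theta_{T,\eta}$ and this monodromy. The preimage of the segment for $\eta=\{i,j\}$ contains an arc from $z_i$ to $z_j$. These arcs draw the plane tree $T$, since $f_z$ is conformal at its roots.

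By the Lyashko--Looijenga theorem, $z$ extends to a continuous semialgebraic function of $x$ on the open simplex, and the arcs vary continuously. At a boundary point of $\Delta_T$, the set of limit values of $z$ is nonempty, connected and finite. So $z$ extends continuously to $\Delta_T$, and it never vanishes. Let $\gamma_T\colon\Delta_T\to\PP$ be the resulting map.

\begin{lemma}\label{l:trees}
\begin{enumerate}[{\rm(i)}]
\item At $\gamma_T(x)$ we have $z_i=z_j$ if and only if $x_\eta=0$ for every edge $\eta$ on the path from $i$ to $j$.
\item If $\gamma_T(x)=\gamma_{T'}(x')$, then either $(T,x)=(T',x')$, or $x$ and $x'$ are vertices corresponding to edges with the same side.
\item Let $\eta_p,\eta_q,\eta_r$ join a vertex of $T$ to $p,q,r$. On $\{x_{\eta_p}>0\}$, let $\alpha_p$ be the continuous argument of $(z_p-z_r)/(z_p-z_q)$ that vanishes at the vertex $x_{\eta_p}=1$. Define $\alpha_q,\alpha_r$ by cyclic permutation. On the open simplex, $\alpha_p+\alpha_q+\alpha_r$ equals $\pi$ if $(\eta_p,\eta_q,\eta_r)$ is in the cyclic order of $T$, and $-\pi$ otherwise.
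\end{enumerate}
\end{lemma}

\begin{proof}
(i) The arc of $\eta$ lies in $\{|f_z|\le x_\eta\}$, and so in the union of the discs of radius $x_\eta^{1/m}$ around the roots. Thus its diameter tends to zero with $x_\eta$, which proves the `if' part. If $x$ has $s$ nonzero coordinates, then exactly $d-s$ critical values vanish, so $f_z$ has exactly $s+1$ distinct roots. Hence there are no other coincidences.

(ii) The two multisets of critical values are proportional. If they have at least two nonzero members, the arguments of their quotients identify the tree and the edges, and the moduli identify $x$. Otherwise apply (i).

(iii) On the open simplex, consider the change of $\arg(\zeta-z_p)$ as $\zeta$ runs from $z_q$ to $z_r$ along the arcs of $\eta_q$ and $\eta_r$. It is a continuous argument of $(z_p-z_r)/(z_p-z_q)$. It tends to zero at the vertex $x_{\eta_p}=1$, because the two arcs shrink to a point different from $z_p$. So it equals $\alpha_p$. The sum of the three changes is an odd multiple of $\pi$, and is therefore invariant under isotopies of the tripod. For a straight symmetric tripod it is the signed angle sum of a triangle.
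\end{proof}

By (i), the open simplex is mapped into $U$ and its boundary into $\PP\setminus U$. For $\emptyset\ne A\subseteq[d]$, let $O_A\subseteq\PP$ be the set where $z_i\ne z_j$ for all $i\in A$ and $j\notin A$. Then $\gamma_T$ maps $\{x_\eta>0\}$ into $O_{A(\eta)}$. It maps the vertex $x_\eta=1$ to the point $z^{A(\eta)}$, where $z^A$ denotes the point whose coordinates are constant on $A$ and on its complement.

\subsection{The hypergraph and the covering}

First cover $U$ by adjoining homogeneous coordinates $w_{ij}=-w_{ji}$ with $w_{ij}^3=z_i-z_j$. The deck group is $G_0=\Z_3^{\binom m2}/\langle(1,\dots,1)\rangle$.

Consider a lift of the open simplex of $T$ to this cover, and an edge $\eta$ with side $A$. The quotients $w_{ij}/w_{i'j'}$ with $i,i'\in A$ and $j,j'\notin A$ extend continuously to $\{x_\eta>0\}$. At the vertex $x_\eta=1$ their values are cube roots of unity. Call the pair formed by $A$ and this family of values the \emph{label} of $\eta$ in the given lift. The vertices of $F$ are all labels that occur. Each lift contributes the edge of $F$ formed by its $d$ labels. For a label $v$ with side $A$, put $\ell_v(g)=\sum_{i\in A}g_i$.

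\begin{lemma}\label{l:F}
Different lifts give different edges, so that $|E(F)|=k!\,\kappa\,|G_0|$. Conditions {\rm(F1)} and {\rm(F2)} hold.
\end{lemma}

\begin{proof}
The labels determine the sides, and hence the underlying tree. In the situation of Lemma~\ref{l:trees}(iii), the label of $\eta_p$ records the value $\nu_p$ of $w_{pr}/w_{pq}$ at the vertex $x_{\eta_p}=1$. Define $\nu_q,\nu_r$ cyclically. From
\[
\frac{w_{pr}}{w_{pq}}\cdot\frac{w_{qp}}{w_{qr}}\cdot\frac{w_{rq}}{w_{rp}}=-1
\]
we get $\nu_p\nu_q\nu_r=-\exp(-\mathrm i(\alpha_p+\alpha_q+\alpha_r)/3)=\exp(\pm2\pi\mathrm i/3)$, with the sign given by the cyclic order. So the labels determine the plane tree.

A deck transformation that preserves the label of $\eta$ is constant on the pairs separated by $\eta$. Every pair is separated by some edge, and any two edges separate a common pair. So a deck transformation that preserves all labels is trivial.

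The forms of an edge of $F$ are unitriangular with respect to the rooted tree, which gives (F1). For (F2), let $e_*$ be a lift of a star with centre $m$. The $k$ edges of a tree other than $\eta$ separate all pairs of vertices except the two ends of $\eta$. The edge with side $\{i\}$ has $i$ as an end. So the only pair not separated by the sides in $\rho$ contains $i$, and likewise $j$. Hence the common kernel of the $\ell_v$, $v\in\rho$, is spanned by the difference of the $i$th and $j$th unit vectors. The form $g_i+g_j$ vanishes on it.
\end{proof}

Next choose integers $a_{ij}=-a_{ji}$, for $i,j\in[m]$, with $\sum_ja_{ij}=0$ for all $i$, such that
\[
a(B,C):=\sum_{i\in B,\,j\in C}a_{ij}\ne0
\]
for all disjoint nonempty $B,C$ with $B\cup C\ne[m]$. Each of these conditions is satisfied by a suitable directed triangle, so a generic choice satisfies all of them. Let $N_0$ be $6$ times the absolute value of the product of these numbers, and let $N$ be coprime to $N_0$.

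For $i\in[d]$ put $\mu_i=\prod_{j\ne i}(z_i-z_j)^{a_{ij}}$. For $A\subseteq[d]$, the function
\[
\mu_A:=\prod_{i\in A}\mu_i=\pm\prod_{i\in A,\,j\notin A}(z_i-z_j)^{a_{ij}}
\]
is regular and nowhere zero on $O_A$. Let $U_N\to U$ be the covering obtained by adjoining the $w_{ij}$ and roots $y_i$ with $y_i^N=\mu_i$. Its deck group $G=G_0\times\Z_N^d$ has odd order. Let $X$ be the normalization of $\overline U$ in $U_N$, and put $D=X\setminus U_N$.

\begin{lemma}\label{l:smooth}
$X$ is smooth, and the stabilizer in $G$ of every point of $D$ has order at least $3N$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the family of those $S$ for which $D_S$ passes through a given point of $\overline U$. Let $g_S\in G$ be the monodromy around $D_S$. Each $S\in\mathcal N\cup\{[m]\}$ is partitioned into at least two \emph{children}, namely its maximal proper subsets among the members of $\mathcal N$ and the singletons.

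The $G_0$-component of $g_S$ is the indicator of the pairs inside $S$. A pair taken from two different children of $S$ lies in $S'\in\mathcal N\cup\{[m]\}$ exactly when $S'\supseteq S$. By triangularity, these components are linearly independent in $G_0$.

For $S\in\mathcal N$, choose a child $B$ that does not contain $m$. The sum of the coordinates in $B$ of the $\Z_N^d$-component of $g_{S'}$ is the order of $\mu_B$ along $D_{S'}$, which is $a(B\cap S',S'\setminus B)$. For $S'\in\mathcal N$ this is zero unless $S'\supseteq S$, and for $S'=S$ it is a unit modulo $N$. So these components are independent over $\Z_N$.

Thus the $g_S$, $S\in\mathcal N$, are a basis of a subgroup isomorphic to $\Z_{3N}^{\mathcal N}$. Locally, $X\to\overline U$ is therefore obtained by taking a $3N$th root of the local equation of each $D_S$, $S\in\mathcal N$. Both claims follow.
\end{proof}

\subsection{Proof of Proposition~\ref{p:pieces}}

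On the open simplex of $T$, choose branches of $\log\mu_1,\dots,\log\mu_d$ such that, for every edge $\eta$ with side $A$, the sum $\sum_{i\in A}\log\mu_i$ tends at the vertex $x_\eta=1$ to the principal logarithm of $\mu_A(z^A)$. This is possible by (F1). The lifts of the open simplices to $U_N$ are now indexed by pairs $(e,g)\in E(F)\times\Z_N^d$, where
\[
y_i=\exp\bigl((\log\mu_i+2\pi\mathrm i\,g_i)/N\bigr).
\]
We call them \emph{cells}. They are pairwise disjoint by Lemma~\ref{l:trees}(ii). Let $v\in e$ have side $A$. The limits of the quotients $w_{ij}/w_{i'j'}$ and of $y_A:=\prod_{i\in A}y_i$ at the corresponding vertex carry exactly the same information as the pair $(v,\ell_v(g))$.

Fix a semialgebraic triangulation of $\overline U$, independent of $N$, in which the $D_S$ and the closures of the open simplices $\gamma_T(\operatorname{int}\Delta_T)$ are subcomplexes. After a barycentric subdivision it lifts to a triangulation of $X$. By Lemma~\ref{l:smooth}, $D$ has $O(|G|/N)=O(N^k)$ simplices.

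On every open simplex of the triangulation that lies in $U$, fix branches of the $\log\mu_i$, using the branches above where they are defined. This assigns an index $g\in\Z_N^d$ to each open simplex in $U_N$. The indices of incident simplices differ by a vector of length $O(1)$. Let $X_\Phi$ be the union of $D$ and the closures of the simplices with index in $\Phi$. Let $P_\Phi\subseteq X_\Phi$ be the union of the closures of the cells $(e,g)$ with $g\in\Phi$.

\emph{Property (a).}
On the closure of the cell $(e,g)$, define $\pi$ by projecting to $\PP$, applying $\gamma_T^{-1}$, and identifying $\Delta_T$ with the face $e(g)$. We check that the definitions agree at a point $p$ in the closure of two cells.

Let $p$ lie over $\gamma_T(x)=\gamma_{T'}(x')$. By Lemma~\ref{l:trees}(ii), $x$ and $x'$ have the same nonzero coordinates, attached to the same sides. Let $A=A(\eta)$ be one of these sides. The functions $w_{ij}/w_{i'j'}$ and $y_A$ extend continuously to the preimage of $O_A$ in $X$, because they are locally bounded there. On each of the two cells they are continuous roots of nowhere zero functions on $\{x_\eta>0\}$, and the two choices of roots agree at $x$. Either $x$ is the vertex, or $T=T'$ and the two choices agree on this whole connected set. In both cases they agree at the vertex. So the two cells assign the same vertex of $K_\Phi$ to $A$, as required.

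We have $Q_\Phi=P_\Phi\cap D$, and the frontier of a $k$-dimensional semialgebraic set has smaller dimension. For $k=2$, an open edge of $\Delta_T$ is mapped to points where exactly two coordinates coincide. There $X\to\PP$ restricts to a finite covering. This proves (a).

\emph{Properties (b) and (c).}
Since $U_N$ is smooth and affine, the pair $(X,D)$ is $(k-1)$-connected by the Lefschetz theorem \cite[\S7]{Mi}. So $\beta_j(X)=O(N^k)$ for $j<k$, and by Poincar\'e duality also for $j>k$.

Let $\Phi^c$ be the complement of $\Phi$. Then $X=X_\Phi\cup X_{\Phi^c}$, and $C=X_\Phi\cap X_{\Phi^c}$ has $O(N^k+\partial\Phi)$ simplices. The Mayer--Vietoris sequence gives $\beta_j(X_\Phi)\le\beta_j(X)+\beta_j(C)$, which settles $j\ne k$. Counting simplices gives
\[
\chi(X_\Phi)=\chi(U)\,|G_0||\Phi|+O(N^k+\partial\Phi).
\]
Since $|\chi(U)||G_0|=k!\,|G_0|=|E(F)|/\kappa$, we obtain (b).

The space $X/D$ is simply connected, so $\pi_1(X/C)$ has $O(N^k+\partial\Phi)$ generators. The same is true for the retract $X_\Phi/C$ of $X/C$. To get (c), attach to $X_\Phi$ the $2$-skeleton of a cone over $C$, and then kill these generators.

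\emph{Property (d).}
Let $\overline B_T\subseteq\overline U$ be the closure of the open simplex of $T$. Its frontier is a full subcomplex, because we have subdivided. Let $\varrho\colon\overline B_T\to[0,1]$ be the simplexwise linear function that is $0$ at the vertices of the frontier and $1$ at the other vertices. Then $B_T=\varrho^{-1}[\frac12,1]$ is a deformation retract of the open simplex $\varrho^{-1}(0,1]$, so it is contractible. Stretching along the join segments gives a semialgebraic map $B_T\to\overline B_T$. It maps $\varrho^{-1}(\frac12,1]$ homeomorphically onto the open simplex, and $\varrho^{-1}(\frac12)$ into the frontier.

Form the fibre product $\widehat P_T=B_T\times_{\overline U}X$, with its projection $\iota$ to $X$. The cell structure of $B_T$ lifts to $\widehat P_T$, and there are $O(N^k)$ cells over $\varrho^{-1}(\frac12)$ by Lemma~\ref{l:smooth}. The group $G$ acts on $\widehat P_T$ with quotient $B_T$. Since $|G|$ is odd, the transfer gives
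\[
H^*(\widehat P_T;\Z_2)^G=H^*(B_T;\Z_2).
\]
The classes $\iota^*c_i(X)$ are $G$-invariant. For $i\ge1$ they therefore vanish modulo two. Let $\widehat P_\Phi$ be the closure of $\iota^{-1}(P_\Phi\setminus Q_\Phi)$ in the disjoint union of the $\widehat P_T$. This proves (d). \qed

\section{Packing}\label{s:pack}

In this section we use only (F1) and (F2).

\begin{proposition}\label{p:pack}
There is an integer $c_0$ such that the following holds for all odd $N$, with $K=\Delta^{(k)}_{c_0N-1}$. There are $O(1)$ sets $\Phi_i\subseteq\Z_N^d$ with $\partial\Phi_i=O(N^k)$, and a simplicial map $\bigsqcup_iK_{\Phi_i}\to K$ that sends distinct $k$-faces to distinct $k$-faces and misses only $O(N^k)$ of the $k$-faces of $K$. The indices $i$ can be grouped into pairs with equal sets $\Phi_i$.
\end{proposition}

We first cover every face the same number of times. We then colour the faces, and use the colours to turn the multiple cover into a single one. The colouring comes from the next lemma.

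\begin{lemma}\label{l:colour}
Let $\phi\in GL_d(\Z)$. Suppose that $\ell\circ\phi=-\ell$ for a nonzero integer linear form $\ell$, or that $\rank(\phi-I)\ge2$. Then for every odd $N$ there is a colouring $\col_\phi$ of $\Z_N^d$ with $O_\phi(1)$ colours such that each colour class has boundary $O_\phi(N^k)$, and $\col_\phi(\phi y)\ne\col_\phi(y)$ for all but $O_\phi(N^k)$ points $y$.
\end{lemma}

\begin{proof}
In the first case, colour $y$ according to whether $\ell(y)\in\{1,\dots,(N-1)/2\}$.

In the second case, regard $\Z_N^d$ as a grid in the torus $\R^d/\Z^d$. The fixed set $Z$ of $\phi$ is a closed subgroup of dimension at most $d-2$. Let $\delta(y)$ be the distance from $y$ to $Z$. Both $\delta(\phi y)$ and the distance from $y$ to $\phi y$ are comparable to $\delta(y)$.

Take a Whitney decomposition of the complement of $Z$ into half-open dyadic cubes with diameters comparable to $\varepsilon\delta$. For small $\varepsilon$, each cube is disjoint from its image, and its image and preimage meet only a bounded number of cubes. So we can colour the cubes greedily, with a bounded number of colours, so that $y$ and $\phi y$ get different colours for all $y\notin Z$. Give $Z$ one more colour.

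There are $O_\phi(N^{d-2})$ grid points within distance $O_\phi(1/N)$ of $Z$. All other grid points lie in cubes of side $2^{-j}\ge1/N$, and there are $O_\phi(2^{j(d-2)})$ cubes of side $2^{-j}$. The number of these points within $1/N$ of the boundary of their cube is at most
\[
\sum_{j\ge0}O_\phi\bigl(2^{j(d-2)}(2^{-j}N)^{d-1}\bigr)=O_\phi(N^{d-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pack}]
\emph{Step 1: a uniform cover.}
Let $t$ be a large constant. A \emph{placement} is a map $\lambda\colon V(F)\to[t]$ under which two distinct vertices can have the same image only if both lie in $e_*$. A \emph{slot} is a triple $(\lambda,e,\omega)$, where $\lambda$ is a placement, $e\in E(F)$, and $\omega\colon[d]\to e$ is a bijection such that $\lambda\circ\omega$ is nondecreasing. We call $\lambda\circ\omega$ the \emph{pattern} of the slot. We claim that there is a multiset $\mathcal L$ of placements such that every nondecreasing sequence in $[t]^d$ is the pattern of the same number $c>0$ of slots.

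The \emph{type} of a pattern is the partition $\nu$ of $d$ given by its multiplicities. Write $|\nu|$ for the number of parts. The type of a placement is the type of its restriction to $e_*$. Distribute a total weight $W_\mu$ evenly over the placements of type $\mu$. By symmetry, all patterns of a given type receive equal weight.

Let $b_{\mu\nu}$ be the average number of slots of type $\nu$ in a placement of type $\mu$. It does not depend on $t$, and $b_{\nu\nu}>0$. An edge that contains all vertices identified by $\lambda$ has the type of $\lambda$, and any other edge has more parts. So $b_{\mu\nu}=0$ unless $\mu=\nu$ or $|\mu|<|\nu|$. We need $\sum_\mu W_\mu b_{\mu\nu}$ to equal the number of patterns of type $\nu$, which has order $t^{|\nu|}$. Solving in order of increasing $|\nu|$ gives rational numbers $W_\nu$ of order $t^{|\nu|}$, which are positive for large $t$. Clearing denominators proves the claim.

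By repeating $\mathcal L$, we may assume that $c$ is even and that $c=|R|$, where $R$ is a product of finite fields, each with more than $|E(F)|$ elements. Number the slots of each pattern by the elements of $R$.

Order $[t]\times\Z_N$ lexicographically, identifying $\Z_N$ with $\{0,\dots,N-1\}$. Listing a $d$-subset $S$ in increasing order gives its pattern in $[t]^d$ and its position $y(S)\in\Z_N^d$. For $\lambda\in\mathcal L$, $e\in E(F)$ and $g\in\Z_N^d$, put
\[
S_{\lambda,e}(g)=\{(\lambda(v),\ell_v(g)):v\in e\}.
\]
If this set has $d$ elements, its increasing listing determines a slot $(\lambda,e,\omega)$. Its position is $L_\omega g$, where $L_\omega\in GL_d(\Z)$ has rows $\ell_{\omega(1)},\dots,\ell_{\omega(d)}$. Hence each $d$-set $S$ arises from exactly one triple $(\lambda,e,g)$ for each slot with the pattern of $S$. So it arises from $c$ triples, and they are numbered by $R$.

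\emph{Step 2: colours.}
Let $(\lambda,e,\omega)$ and $(\lambda,e',\omega')$ be slots with the same placement and the same pattern, with $e\ne e'$. We claim that $\phi=L_{\omega'}L_\omega^{-1}$ satisfies the assumption of Lemma~\ref{l:colour}.

Wherever $\omega$ and $\omega'$ differ, their values are two vertices $v_i,v_j$ of $e_*$, and the corresponding row of $L_{\omega'}-L_\omega$ is $g_j-g_i$. If this matrix has rank less than two, only one pair $\{i,j\}$ occurs. It occurs in only one row, since otherwise $e=e'$. Thus $e=\rho\cup\{v_i\}$ and $e'=\rho\cup\{v_j\}$. By (F2), $\phi$ fixes all coordinates but one, and sends that one to its negative plus a combination of the others. So $\phi$ is a reflection, and the claim follows.

Let the \emph{colour} of a $d$-set $S$ consist of its pattern and the values $\col_\phi(y(S))$ for all such $\phi$. The set $\mathcal C$ of possible colours can be taken independent of $N$. Given $\lambda\in\mathcal L$, call $g$ \emph{good} if the sets $S_{\lambda,e}(g)$, $e\in E(F)$, all have $d$ elements and have pairwise different colours. By Lemma~\ref{l:colour}, all but $O(N^k)$ points $g$ are good.

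The \emph{state} of a good $g$ is the list of the slots and colours of these sets. There are $O(1)$ states. A unit step in $g$ changes a slot only if two of the values $\ell_v(g)$, $v\in e$, are within $O(1)$ of each other, or one is within $O(1)$ of zero. Together with Lemma~\ref{l:colour}, this shows that the set $\Phi$ of good points with a given state has $\partial\Phi=O(N^k)$.

\emph{Step 3: a single cover.}
Put $V=R^{\mathcal C}$ and $c_0=t|V|$, and take $[t]\times\Z_N\times V$ as the vertex set of $K$. All but $O(N^k)$ of the $k$-faces of $K$ project to a $d$-set $S\subseteq[t]\times\Z_N$. Define the \emph{value} of such a face as $\sum u[\col S]\in R$, where $u$ runs over the $V$-components of its vertices.

Fix $\lambda\in\mathcal L$ and a state, with its set $\Phi$, its colours $\gamma_e$ and its slot numbers $j_e$. Put
\[
\Sigma_e=\Bigl\{u\in V^e:\sum_{v\in e}u_v[\gamma_e]=j_e\Bigr\}.
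\]
We claim that some $\mathcal W\subseteq V^{V(F)}$ projects bijectively onto every $\Sigma_e$. It suffices to prove this when $R$ is a field, and then to take the product.

Let $\Sigma\subseteq V^{V(F)}$ be the affine space defined by all these equations. It projects onto $\Sigma_e$. Indeed, the equation of $e'\ne e$ can be solved for $u_v[\gamma_{e'}]$ with $v\in e'\setminus e$, and this variable appears in no other equation because the colours are distinct. So the linear parts of the $|E(F)|$ projections have kernels of the same codimension. These kernels have a common complement, which we build one vector at a time: a vector space over $R$ is not a union of $|E(F)|$ proper subspaces. A translate of this complement inside $\Sigma$ is the required $\mathcal W$.

For each $u\in\mathcal W$, take a copy of $K_\Phi$ and map it to $K$ by $(v,x)\mapsto(\lambda(v),x,u_v)$. Do this for all $\lambda\in\mathcal L$ and all states. A face over $S$ with value $j$ can be hit only through the triple $(\lambda,e,g)$ for $S$ with number $j$. If this $g$ is good, the face is hit for exactly one $u$. So no face is hit twice, and only $O(N^k)$ faces are missed. Finally, $|\mathcal W|=c^{d|\mathcal C|-1}$ is even, so the copies can be paired.
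\end{proof}

\section{Gluing}\label{s:glue}

We now prove Theorem~\ref{t:main}. Increasing $n$ by $O(1)$, we may assume that $n+1=c_0N$ with $N$ coprime to $N_0$. Put $K=\Delta_n^{(k)}$ and take the sets $\Phi_i$ from Proposition~\ref{p:pack}. Call a $k$-face of $K$ \emph{covered} if it is the image of a $k$-face of some $K_{\Phi_i}$. Let $P=\bigsqcup_iP_{\Phi_i}$ and $Q=\bigsqcup_iQ_{\Phi_i}$, and let $\pi\colon P\to|K|$ be the composite map. It is a homeomorphism over each open covered face. By Proposition~\ref{p:pieces}(b),
\begin{equation}\label{e:total}
\sum_i\beta_k(X_{\Phi_i})\le\frac1\kappa\binom{n+1}{k+1}+O(n^k).
\end{equation}

\subsection{The case $k\ge3$}

We construct a form to which Lemma~\ref{l:form} applies. Let $Y$ be a disjoint union of copies of $X$, one for each $i$, where the two copies in a pair get opposite orientations. Thus $P\subseteq Y$. Let $\widehat P=\bigsqcup_i\widehat P_{\Phi_i}$, with its maps $\iota\colon\widehat P\to Y$ and $\widehat\pi=\pi\circ\iota$.

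For a covered face $\sigma$, let $c_\sigma$ be the fundamental chain of the closure of $\widehat\pi^{-1}(\operatorname{int}\sigma)$, oriented as $\sigma$. Its boundary lies in $\iota^{-1}(Q)$. We extend $\sigma\mapsto c_\sigma$ linearly. Fix a general position linear map $h\colon|K|\to\R^{2k}$.

Let $\Gamma=\Z_2$ act on Cartesian squares by exchanging the factors. For an oriented smooth $2k$-manifold $E$, it acts on the normal bundle of the diagonal by $-1$, which preserves orientation. So there is an equivariant Thom class
\[
\Th_E\in H^{2k}_\Gamma(E^2,E^2\setminus\mathrm{diag};\Z).
\]
We fix its sign so that, after forgetting the action, it evaluates on the product of two $k$-chains to their intersection number.

Let $Z\subseteq\widehat P^2$ be the preimage of the union of all products $\sigma\times\tau$ of disjoint faces of $K$ with $\dim\sigma+\dim\tau<2k$. The square of $h\widehat\pi$ maps $Z$ off the diagonal by general position. So does the square of $\iota$, because $\widehat\pi$ factors through $\iota$. Pulling back by these squares, we define
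\[
\xi=(h\widehat\pi)^*\Th_{\R^{2k}}-\iota^*\Th_Y\in H^{2k}_\Gamma(\widehat P^2,Z;\Z).
\]

We claim that $\xi$ restricts to zero on the diagonal. The equivariant cohomology of the diagonal is $H^*(\widehat P\times B\Gamma;\Z)$. Let $\epsilon\in H^2(B\Gamma;\Z)$ be the Chern class of the complex sign representation, so that $2\epsilon=0$. The restriction of $\iota^*\Th_Y$ is the Euler class of $\iota^*TX$ tensored with this representation. On each component it is
\[
\pm\sum_{j=0}^k\iota^*c_j(X)\,\epsilon^{k-j}.
\]
The term with $j=k$ vanishes because $\dim\widehat P<2k$. The terms with $0<j<k$ vanish by Proposition~\ref{p:pieces}(d). So the restriction is $\epsilon^k$. The same calculation for $\R^{2k}=\C^k$ also gives $\epsilon^k$, which proves the claim.

The diagonal is disjoint from $Z$, so $\xi$ lifts to $H^{2k}_\Gamma(\widehat P^2,Z\cup\mathrm{diag};\Z)$. The action is free off the diagonal, so this is the ordinary cohomology of the quotient pair. Hence the lift is represented by a $\Gamma$-invariant singular cocycle $b$ that vanishes on $Z$. For covered faces put
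\[
\Theta(\sigma,\tau)=b(c_\sigma\times c_\tau),
\]
where $\times$ is the shuffle product. Exchanging the factors multiplies this product by $(-1)^k$, so $\Theta$ is $(-1)^k$-symmetric.

If $\sigma$ and $\tau$ are disjoint, then $c_\sigma\times c_\tau$ is a cycle relative to $Z$, and $\iota(c_\sigma)$ is disjoint from $\iota(c_\tau)$. Therefore $\Theta(\sigma,\tau)=h(\sigma)\cdot h(\tau)$. If one of $\sigma,\tau$ is not covered, we define $\Theta(\sigma,\tau)$ by this formula when they are disjoint, and as zero otherwise.

If $z,z'$ are combinations of covered faces and $c_z,c_{z'}$ are cycles, then the term coming from $\R^{2k}$ vanishes. So
\begin{equation}\label{e:cycles}
\Theta(z,z')=-\Omega_Y(\iota_*c_z,\iota_*c_{z'}).
\end{equation}
Let $L$ consist of the chains $z\in C_k(K;\Z)$ such that
\begin{itemize}
\item $z$ uses only covered faces;
\item $c_z$ is a cycle;
\item for each pair $\{i,i'\}$, the parts of $\iota_*c_z$ in the copies $i$ and $i'$ represent the same class in $H_k(X_{\Phi_i};\Q)$.
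\end{itemize}
Paired copies have opposite orientations, so $\Theta$ vanishes on $L\times L$ by~\eqref{e:cycles}. The first two conditions have corank $O(n^k)$, by Propositions~\ref{p:pack} and~\ref{p:pieces}(d). The third has corank at most half of the sum in~\eqref{e:total}. By Lemma~\ref{l:form}, $K$ PL embeds into a connected sum of at most
\[
\frac1{2\kappa}\binom{n+1}{k+1}+O(n^k)
\]
copies of $S^k\times S^k$. This proves Theorem~\ref{t:main} for $k\ge3$.

\subsection{The case $k=2$}

Theorem~\ref{t:PT} is not available here, so we build the embedding directly. For each pair $\{i,i'\}$, take the double of a regular neighbourhood of $X_{\Phi_i}$ in $X$. It contains disjoint copies of $P_{\Phi_i}$ and $P_{\Phi_{i'}}$, and its Euler characteristic is $2\chi(X_{\Phi_i})$. Let $M$ be the connected sum of all components of these doubles, formed away from $P$. It is a closed oriented PL $4$-manifold containing $P$. By Proposition~\ref{p:pieces}(b) and~\eqref{e:total},
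\begin{equation}\label{e:chi}
\chi(M)\le\frac1{10}\binom{n+1}3+O(n^2).
\end{equation}
The regular neighbourhood has at most $\beta_0(X_{\Phi_i})+\beta_3(X_{\Phi_i})=O(n^2)$ boundary components. So, by Proposition~\ref{p:pieces}(c) and the Seifert--van Kampen theorem, $\pi_1(M)$ is normally generated by $O(n^2)$ elements.

A surgery on a circle raises $\chi$ by two and replaces $\pi_1$ by a quotient. We can therefore afford $O(n^2)$ such surgeries. We use three operations on a subpolyhedron $J\subseteq M$ of dimension at most two.
\begin{enumerate}[(O1)]
\item Two points of $J$ can be joined by an arc that is otherwise disjoint from $J$. This holds because $J$ has codimension at least two.
\item After one surgery away from $J$, a given circle $C\subseteq J$ bounds a locally flat disc that meets $J$ only in $C$.

To see this, map $J\cup(C\times[0,1])$ to $M$ by projecting the annulus onto $C=C\times\{0\}$. Put this map in general position while keeping it fixed on $J$ \cite[Chapter~5]{RS}. The annulus then has only finitely many double points off $C$, and finitely many locally knotted points, all interior. So for small $\varepsilon$ the annulus $C\times[0,\varepsilon]$ is embedded, locally flat, and meets $J$ only in $C$. Perform surgery on $C\times\{\varepsilon\}$, with a framing whose first vector points along the annulus.
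\item A collapsible subpolyhedron can be shrunk to a point. A locally flat disc can be flattened onto an arc, identifying two given complementary arcs of its boundary.

Both are realized by semialgebraic maps $M\to M$ that make no other identifications. Indeed, the former has a ball as its regular neighbourhood, and the latter is a flat disc in a suitable ball. After each such step we retriangulate, so that the image of $J$ is again a subpolyhedron.
\end{enumerate}

Start with $J=P$. By Proposition~\ref{p:pieces}(a), the graph $Q$ has size $O(n^2)$. It consists of the subgraphs $\pi^{-1}(v)$, for vertices $v$ of $K$, and of open arcs that are mapped homeomorphically onto open edges of $K$.

For each $v$, connect the components of $\pi^{-1}(v)$ by (O1), and shrink a spanning tree of the result by (O3). Its remaining edges become circles. Fill each of them by (O2) and shrink the disc by (O3).

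Now any two arcs over the same edge of $K$ form a circle. Fill it by (O2) and flatten the disc by (O3). Repeat until at most one arc lies over each edge. At this point $J$ is a regular cell complex isomorphic to the union of the covered faces.

Add the missing vertices as points, the missing edges by (O1), and the $O(n^2)$ missing triangles by (O2). Then $J$ is homeomorphic to $|K|$, and hence PL homeomorphic to it by the Hauptvermutung for $2$-complexes~\cite{Pa}. Finally, kill $\pi_1(M)$ by $O(n^2)$ surgeries on circles, which miss $J$ by general position.

We have used $O(n^2)$ surgeries in total, so~\eqref{e:chi} still holds. The manifold is now closed and simply connected, so $\beta_2(M;\Z_2)=\chi(M)-2$. This completes the proof of Theorem~\ref{t:main}. \qed

\section{Conclusions and open problems}\label{s:open}

\subparagraph{The additive constant.}
Theorem~\ref{t:main} matches~\eqref{e:kuhnel} up to a term of order $n^k$. We lose this amount at infinity in the branched covers, along the boundaries of the sets $\Phi_i$, and in the gluing. The method therefore does not give exact values. Proposition~\ref{p:parity} shows that an exact answer must take parity into account.

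\begin{problem}
Let $k\ge2$. Is it true for all large $n$ that $\Delta_n^{(k)}$ embeds into the connected sum of $\bigl\lceil\binom{n-k-1}{k+1}/\binom{2k+2}{k+1}\bigr\rceil$ copies of $S^k\times S^k$?
\end{problem}

For $k=2$ our manifolds are simply connected, but we do not identify them. So even the asymptotic version of this problem is not settled here for that particular target.

\subparagraph{Triangulations.}
The natural triangulations of our manifolds have many vertices outside the embedded complex.

\begin{problem}
Let $k\ge2$. Are there triangulated closed $2k$-manifolds with $n$ vertices, for $n\to\infty$, such that $\beta_k=(1-o(1))\binom n{k+1}/\binom{2k+1}{k+1}$?
\end{problem}

\begin{thebibliography}{99}\small
\bibitem{Ad} J. F. Adams. On the non-existence of elements of Hopf invariant one. \emph{Ann. of Math.} 72 (1960).
\bibitem{A} K. Adiprasito. Combinatorial Lefschetz theorems beyond positivity. arXiv:1812.10454.
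\bibitem{AH} K. Adiprasito and J. Hakavuori. Of links and rings. arXiv:2612.37506.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.
\bibitem{DP} C. De Concini and C. Procesi. Wonderful models of subspace arrangements. \emph{Selecta Math.} 1 (1995).
\bibitem{DS} S. Dzhenzher and A. Skopenkov. A quadratic estimation for the K\"uhnel conjecture on embeddings. arXiv:2208.04188.
\bibitem{GMP} X. Goaoc, I. Mabillard, P. Pat\'ak, Z. Pat\'akov\'a, M. Tancer and U. Wagner. On generalized Heawood inequalities for manifolds: a van Kampen--Flores-type nonembeddability result. \emph{Israel J. Math.} 222 (2017).
\bibitem{Ha} J. Harer. The virtual cohomological dimension of the mapping class group of an orientable surface. \emph{Invent. Math.} 84 (1986).
\bibitem{Hi} F. Hirzebruch. Arrangements of lines and algebraic surfaces. In \emph{Arithmetic and Geometry II}, Birkh\"auser, 1983.
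\bibitem{Ka} M. Kapranov. Veronese curves and Grothendieck--Knudsen moduli space $\overline M_{0,n}$. \emph{J. Algebraic Geom.} 2 (1993).
\bibitem{Ke} P. Keevash. The existence of designs. arXiv:1401.3665.
\bibitem{K94} W. K\"uhnel. Manifolds in the skeletons of convex polytopes, tightness, and generalized Heawood inequalities. In \emph{Polytopes: Abstract, Convex and Computational}, Kluwer, 1994.
\bibitem{K23} W. K\"uhnel. Generalized Heawood numbers. \emph{Electron. J. Combin.} 30(4) (2023), P4.17.
\bibitem{LZ} S. Lando and A. Zvonkin. \emph{Graphs on Surfaces and Their Applications}. Springer, 2004.
\bibitem{Lo} E. Looijenga. The complement of the bifurcation variety of a simple singularity. \emph{Invent. Math.} 23 (1974).
\bibitem{Mi} J. Milnor. \emph{Morse Theory}. Princeton University Press, 1963.
\bibitem{Pa} C. Papakyriakopoulos. A new proof of the invariance of the homology groups of a complex. \emph{Bull. Soc. Math. Gr\`ece} 22 (1943).
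\bibitem{PT} P. Pat\'ak and M. Tancer. Embeddings of $k$-complexes into $2k$-manifolds. \emph{Discrete Comput. Geom.} 71 (2024). arXiv:1904.02404.
\bibitem{RY} G. Ringel and J. W. T. Youngs. Solution of the Heawood map-coloring problem. \emph{Proc. Nat. Acad. Sci. USA} 60 (1968).
\bibitem{RS} C. Rourke and B. Sanderson. \emph{Introduction to Piecewise-Linear Topology}. Springer, 1972.
\bibitem{SY} M. Shiota and M. Yokoi. Triangulations of subanalytic sets and locally subanalytic manifolds. \emph{Trans. Amer. Math. Soc.} 286 (1984).
\end{thebibliography}
\end{document}
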